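\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{ufact}{Fact}
\newtheorem{ucor}[ufact]{Corollary}
\newtheorem*{THMA}{Theorem A}
\newtheorem*{THMB}{Theorem B}
\newtheorem*{THMC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\otp}{otp}
\DeclareMathOperator{\acc}{acc}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\RO}{RO}
\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\rest{\mathbin\upharpoonright}
\newcommand\conc{{}^\smallfrown}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\newcommand\gch{\textsf{\textup{GCH}}}
\newcommand\DR{\textup{DR}}

\title{Souslin trees and distributive Aronszajn trees at inaccessible cardinals}
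\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is proved that large cardinals imply the existence of Souslin trees. Every non-Mahlo inaccessible cardinal above a strongly compact cardinal carries a Souslin tree, and under Martin's Maximum so does every non-Mahlo inaccessible. The generalized Souslin hypothesis is therefore refuted by an extendible cardinal, and by a huge cardinal.

It is also proved, in $\zfc$, that an inaccessible cardinal $\kappa$ is weakly compact iff there is no normal ${<}\kappa$-distributive $\kappa$-Aronszajn tree, and the Boolean algebras of such trees are characterized. In particular, if all Aronszajn trees are special, then there are no inaccessible cardinals.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\kappa$ be a regular uncountable cardinal. A \emph{$\kappa$-tree} is a tree of height $\kappa$ whose levels have size $<\kappa$. It is \emph{Aronszajn} if it has no cofinal branch, and \emph{Souslin} if, in addition, all of its antichains have size $<\kappa$. It is \emph{normal} if each node is comparable with a node of every level. We call it \emph{distributive} if forcing with it adds no sequence of ordinals of length $<\kappa$. Following Todorcevic \cite{To}, a $\kappa$-tree $T$ is \emph{special} if some map $r:T\rightarrow T$ sends each non-minimal node strictly below itself, and each fiber of $r$ is a union of fewer than $\kappa$ antichains. For normal $\kappa$-Aronszajn trees,
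$$\text{Souslin}\implies\text{distributive}\implies\text{not special}.$$

Brodsky and Rinot \cite{BR1} record three conjectures, each saying that under $\gch$ an Aronszajn tree at a successor cardinal can be upgraded to one further to the left in this diagram. They obtain a distributive $\lambda^+$-Aronszajn tree, for $\lambda$ singular, from $\gch$ and $\square(\lambda^+,{<}\lambda)$. Here we study the same problem at inaccessible cardinals; nothing below settles the successor case. The background is as follows.

\begin{ufact}\label{fact1} Let $\kappa$ be a strongly inaccessible cardinal.
\begin{enumerate}
\item (Jensen, \cite{Je}) If $V=L$, then $\kappa$ is weakly compact iff there is no $\kappa$-Souslin tree.
\item (Brodsky and Rinot, \cite[\S4]{BR2}) If $\diamondsuit(S)$ holds for a nonreflecting stationary $S\s\kappa$, then there is a $\kappa$-Souslin tree.
\item (Goldberg, \cite[\S2]{Go}) If some $\delta\le\kappa$ is $\kappa$-strongly compact, then $\diamondsuit(\kappa)$ holds.
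\end{enumerate}
\end{ufact}

Souslin trees are usually built from square sequences or nonreflecting stationary sets, and large cardinals work against both. For instance, $\square(\kappa)$ fails above a strongly compact cardinal, and the successor of a singular limit of strongly compact cardinals carries no Aronszajn tree at all \cite{MS}. One might expect the \emph{generalized Souslin hypothesis}, that no regular uncountable $\kappa$ carries a Souslin tree, to be compatible with all large cardinals. It is not.

\begin{THMA} Suppose that $\kappa$ is a strongly inaccessible cardinal that is not Mahlo.

There exists an $\aleph_1$-complete $\kappa$-Souslin tree in either of the following cases:
\begin{enumerate}
\item $\kappa$ carries a countably complete uniform ultrafilter (e.g., $\kappa$ is above a strongly compact cardinal);
\item Martin's Maximum holds.
\end{enumerate}
\end{THMA}

\begin{ucor}\label{cor2} If there is a huge cardinal, or an inaccessible above a strongly compact cardinal, then the generalized Souslin hypothesis fails. If there is an extendible cardinal, then a proper class of cardinals carry Souslin trees.
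\end{ucor}

Both hypotheses of Theorem~A are used only through a stationary reflection principle. That principle gives a diamond sequence, as in Fact~\ref{fact1}(3). We then have to seal antichains along a set that may well reflect, so that a branch through a singular level must anticipate stationarily many unrelated antichains. We handle this by scheduling each of them at its own ordinal of large cofinality. The argument is in the spirit of Shelah's singular compactness theorem for transversals \cite{Sh}.

\medskip

In $\zfc$ alone, diamond is not available at an inaccessible (see \cite{BN}). Nevertheless, Jensen's characterization becomes a theorem of $\zfc$ once ``Souslin'' is replaced by ``distributive''. This gives the inaccessible form of Conjecture~3 of \cite{BR1}, with no assumption on cardinal arithmetic.

\begin{THMB} For a strongly inaccessible cardinal $\kappa$, the following are equivalent:
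\begin{enumerate}
\item $\kappa$ is not weakly compact;
\item there is a $\kappa$-Aronszajn tree that is not special;
\item for every infinite regular $\chi<\kappa$, there is a normal, $\chi$-complete, distributive $\kappa$-Aronszajn tree.
\end{enumerate}
\end{THMB}

Extending work of Laver and Shelah \cite{LS}, Golshani and Hayut \cite{GH} produced a model in which all Aronszajn trees at successors of regular cardinals are special. Since the least inaccessible is not weakly compact, Theorem~B limits how far this can be taken.

\begin{ucor} If every Aronszajn tree is special, then there are no strongly inaccessible cardinals.
\end{ucor}

The proof of Theorem~B also identifies the forcing notions that arise from these trees. Call a $\kappa$-sequence of maximal antichains of a poset an \emph{obstruction} if it is impossible to choose one condition from each antichain so that the chosen conditions are pairwise compatible.

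\begin{THMC} Suppose that $\kappa$ is strongly inaccessible and not weakly compact.
\begin{enumerate}
\item A complete Boolean algebra is the regular open algebra of a normal distributive $\kappa$-Aronszajn tree iff it is distributive, has a dense subset of size $\le\kappa$, and has an obstruction.
\item There is a normal distributive $\kappa$-Aronszajn tree $T$ such that, for every distributive poset $\mathbb P$ of size $\le\kappa$, the product $\mathbb P\times T$ is forcing equivalent to a normal distributive $\kappa$-Aronszajn tree.
\end{enumerate}
\end{THMC}

\subsection*{Conventions}
From now on, $\kappa$ is a strongly inaccessible cardinal and $\chi<\kappa$ is an infinite regular cardinal. \emph{Inaccessible} means strongly inaccessible. A poset is \emph{distributive} if it adds no sequence of ordinals of length $<\kappa$, and \emph{$\chi$-closed} if its decreasing sequences of length $<\chi$ have lower bounds. Posets have a largest element, and trees are used as posets under the reverse order.

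\subsection*{Notation}
We write $E^\kappa_\theta:=\{\alpha<\kappa\mid\cf(\alpha)=\theta\}$, and similarly $E^\kappa_{>\theta}$ and $E^\kappa_{\ge\theta}$. For a set of ordinals $C$, let $\acc(C):=\{\alpha\in C\mid\sup(C\cap\alpha)=\alpha>0\}$. A \emph{subtree} of ${}^{<\kappa}\kappa$ is a nonempty subset $T$ closed under initial segments. Its $\alpha^{\text{th}}$ level is $T_\alpha:=T\cap{}^\alpha\kappa$, and $T\rest\beta:=\bigcup_{\alpha<\beta}T_\alpha$. It is \emph{$\chi$-complete} if it contains the union of each of its chains of size $<\chi$. As $\kappa$ is inaccessible, every subtree of ${}^{<\kappa}2$ of height $\kappa$ is a $\kappa$-tree.

\subsection*{Organization of this paper}
In Section~\ref{sec1}, diamond is derived from reflection. In Section~\ref{sec2}, we construct the Souslin tree and prove Theorem~A (see Corollary~\ref{corA}). In Section~\ref{sec3}, trees with large levels are converted into $\kappa$-trees, which yields the first clause of Theorem~C (see Theorem~\ref{algebras}). In Section~\ref{sec4}, we prove Theorem~B and the second clause of Theorem~C (see Corollaries \ref{corB} and~\ref{corC}). The last two sections do not depend on the first two.

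\section{Diamond from reflection}\label{sec1}

The following is a weak, unbounded form of the diagonal reflection principles of Larson \cite{La} and Fuchs (see \cite{FL}).

\begin{defn} $\DR(\kappa)$ asserts that for every sequence $\langle S_i\mid i<\kappa\rangle$ of stationary subsets of $E^\kappa_\omega$, there is $\alpha\in E^\kappa_{>\omega}$ for which $\{i<\alpha\mid S_i\cap\alpha\text{ is stationary in }\alpha\}$ is cofinal in $\alpha$.
\end{defn}

The next lemma uses standard arguments, due to Solovay \cite{So} for Clause~(1), and to Foreman, Magidor and Shelah \cite{FMS} and Larson \cite{La} for Clause~(2). We include them for completeness.

\begin{lemma}\label{getDR} Each of the following implies $\DR(\kappa)$:
\begin{enumerate}
\item $\kappa$ carries a countably complete uniform ultrafilter;
\item Martin's Maximum.
\end{enumerate}
\end{lemma}
\begin{proof} Let $\langle S_i\mid i<\kappa\rangle$ be a sequence of stationary subsets of $E^\kappa_\omega$.

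(1) Let $j:V\rightarrow M$ be the ultrapower map, and put $\rho:=\sup(j[\kappa])$. Uniformity gives $\rho<j(\kappa)$. Also, $\cf(\rho)=\kappa$, so $\rho$ has uncountable cofinality in $M$.

The map $j$ is continuous at ordinals of countable cofinality. Hence, for each club $c\s\rho$, the set $\{\gamma<\kappa\mid j(\gamma)\in c\}$ is cofinal in $\kappa$ and closed under suprema of $\omega$-sequences, so it meets every $S_i$. Thus $j(S_i)\cap\rho$ is stationary in $\rho$ for all $i<\kappa$. The indices $j(i)$ are cofinal in $\rho$, so in $M$ the ordinal $\rho$ is as required for $j(\langle S_i\mid i<\kappa\rangle)$. Now apply elementarity.

(2) Fix a regressive map $h:\acc(\omega_1)\rightarrow\omega_1$ with $h^{-1}\{\iota\}$ stationary for all $\iota<\omega_1$. Let $\mathbb P$ consist of all strictly increasing continuous maps $p:\zeta+1\rightarrow\kappa$, with $\zeta<\omega_1$, such that
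$$p(\xi)\in S_{p(h(\xi))}\quad\text{for every nonzero limit }\xi\le\zeta.$$
The order is extension. Let $\Theta$ be a large regular cardinal.

\begin{claim} For $p\in\mathbb P$, $\zeta\in\omega_1\setminus\dom(p)$ and $\gamma<\kappa$, there is $q\le p$ with $\dom(q)=\zeta+1$ and $q(\zeta)>\gamma$.
\end{claim}
\begin{proof} We use induction on $\zeta$. The successor step is clear. If $\zeta$ is a limit, first extend $p$ so that $h(\zeta)\in\dom(p)\s\zeta$. Take a countable $M\prec H_\Theta$ containing $\mathbb P,p,\gamma,\zeta$ such that $\beta:=\sup(M\cap\kappa)$ belongs to $S_{p(h(\zeta))}$. By the induction hypothesis, there is a decreasing $\omega$-sequence of extensions of $p$ in $M$ whose domains converge to $\zeta$ and whose maximal values converge to $\beta$. Add the pair $(\zeta,\beta)$ to its union.
\end{proof}

\begin{claim} $\mathbb P$ preserves stationary subsets of $\omega_1$.
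\end{claim}
\begin{proof} Let $A\s\omega_1$ be stationary, and let $p$ force that $\dot C$ is a club in $\omega_1$. By Fodor's lemma, $A':=A\cap h^{-1}\{\iota\}$ is stationary for some $\iota$, and we may assume that $\iota\in\dom(p)$. Choose $N\prec H_\Theta$ containing $\mathbb P,p,\dot C$, with $\omega_1\s N$ and $N\cap\kappa\in S_{p(\iota)}$. Then choose a countable $M\prec N$ containing the same objects, such that $M\cap\kappa$ is cofinal in $N\cap\kappa$ and $\delta:=M\cap\omega_1$ is in $A'$. The union of an $M$-generic sequence below $p$, together with the pair $(\delta,N\cap\kappa)$, is a condition. It forces $\delta\in\dot C\cap A$.
\end{proof}

Martin's Maximum now provides a strictly increasing continuous $f:\omega_1\rightarrow\kappa$ with $f(\xi)\in S_{f(h(\xi))}$ for all $\xi\in\acc(\omega_1)$. Put $\alpha:=\sup(f[\omega_1])$. For each $\iota<\omega_1$, the set $S_{f(\iota)}$ includes $f[h^{-1}\{\iota\}]$, which is stationary in $\alpha$. So $\alpha$ is as required.
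\end{proof}

\begin{lemma}\label{getdiamond} Suppose that $\DR(\kappa)$ holds, and that $K\s\kappa$ is a club of singular strong-limit cardinals.

Then $\diamondsuit(S)$ holds for $S:=K\cap E^\kappa_{>\omega}$.
\end{lemma}
\begin{proof} Fix pairwise disjoint stationary subsets $\langle S_i\mid i<\kappa\rangle$ of $E^\kappa_\omega$. Fix also an enumeration $\langle a_i\mid i<\kappa\rangle$ of the bounded subsets of $\kappa$ in which each set occurs cofinally often. For $\alpha\in S$, let
$$x_\alpha:=\{i<\alpha\mid S_i\cap\alpha\text{ is stationary in }\alpha\},\qquad
\mathcal A_\alpha:=\Big\{\alpha\cap\bigcup_{i\in y}a_i\ \Big|\ y\s x_\alpha\Big\}.$$
Disjointness gives $|x_\alpha|\le\cf(\alpha)$, so that $|\mathcal A_\alpha|\le 2^{\cf(\alpha)}<\alpha$.

\begin{claim}\label{guess} For every $X\s\kappa$ and every club $D\s\kappa$, there is $\alpha\in S\cap D$ with $X\cap\alpha\in\mathcal A_\alpha$.
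\end{claim}
\begin{proof} Choose a strictly increasing $g:\kappa\rightarrow\kappa$ with $a_{g(\gamma)}=X\cap\gamma$ for all $\gamma$. Shrinking $D$, we may assume that $D\s K$ and that each element of $D$ is closed under $g$. Apply $\DR(\kappa)$ to $\langle S_{g(\gamma)}\cap D\mid\gamma<\kappa\rangle$. The resulting $\alpha$ is a limit of points of $D$, so it lies in $S\cap D$. For cofinally many $\gamma<\alpha$ we have $g(\gamma)\in x_\alpha$, and $X\cap\alpha$ is the union of the corresponding sets $a_{g(\gamma)}$.
\end{proof}

We finish with Kunen's argument \cite[II.7]{Ku}. Write $\mathcal A_\alpha=\{A^i_\alpha\mid i<\alpha\}$, fix a bijection $\pi:\kappa\times\kappa\leftrightarrow\kappa$, and put $Z^i_\alpha:=\{\beta<\alpha\mid\pi(i,\beta)\in A^i_\alpha\}$. If $\diamondsuit(S)$ fails, then for each $i<\kappa$ there are $X_i\s\kappa$ and a club $D_i\s\kappa\setminus(i+1)$ such that $X_i\cap\alpha\ne Z^i_\alpha$ for all $\alpha\in S\cap D_i$. Let $X:=\{\pi(i,\beta)\mid i<\kappa,\ \beta\in X_i\}$. By Claim~\ref{guess}, there is $\alpha\in S\cap\bigtriangleup_{i<\kappa}D_i$, closed under $\pi$, with $X\cap\alpha=A^i_\alpha$ for some $i<\alpha$. Then $Z^i_\alpha=X_i\cap\alpha$, a contradiction.
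\end{proof}

\section{Sealing antichains along a reflecting set}\label{sec2}

In the next theorem, $S$ is allowed to reflect at singular ordinals.

\begin{thm}\label{souslin} Suppose that $S\s E^\kappa_{\ge\chi}$ is stationary, that $\diamondsuit(S)$ holds, and that $S\cap\alpha$ is nonstationary in $\alpha$ for every inaccessible $\alpha<\kappa$.

Then there exists a normal $\chi$-complete $\kappa$-Souslin tree.
\end{thm}
\begin{proof} Intersecting $S$ with a club, we may assume that it consists of uncountable strong-limit cardinals. Then $S\cap\alpha$ is nonstationary for every regular uncountable $\alpha<\kappa$, since it is bounded in $\alpha$ unless $\alpha$ is inaccessible.

A bijection from $\kappa$ to ${}^{<\kappa}2$ maps $\beta$ onto ${}^{<\beta}2$ for club many $\beta$. So $\diamondsuit(S)$ provides a sequence $\langle A_\beta\mid\beta\in S\rangle$ such that every $A\s{}^{<\kappa}2$ satisfies $A\cap{}^{<\beta}2=A_\beta$ for stationarily many $\beta\in S$.

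We define a subtree $T\s{}^{<\kappa}2$ level by level. Let $T_0:=\{\emptyset\}$ and $T_{\alpha+1}:=\{t\conc\langle i\rangle\mid t\in T_\alpha,\ i<2\}$. Suppose that $\beta$ is a nonzero limit ordinal and $T\rest\beta$ has been defined. Say that $\varepsilon\le\beta$ \emph{catches} a set $A$ if $A\cap(T\rest\varepsilon)$ is a maximal antichain of $T\rest\varepsilon$. Call $\beta$ \emph{active} if the following hold:
\begin{itemize}
\item $\beta\in S$, and $A_\beta$ is a maximal antichain of $T\rest\beta$;
\item for every infinite cardinal $\theta<\beta$ and every $\gamma<\beta$, at least $\theta^+$ many ordinals in $(\gamma,\beta)$ have cofinality $>\theta$ and catch $A_\beta$.
\end{itemize}
Let $B_\beta:=\{t\in{}^\beta2\mid\forall\alpha<\beta\,(t\rest\alpha\in T_\alpha)\}$, and put
$$T_\beta:=\begin{cases}
\{t\in B_\beta\mid t\text{ extends an element of }A_\beta\},&\text{if }\beta\text{ is active};\\
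B_\beta,&\text{otherwise}.
\end{cases}$$
Levels of cofinality $<\chi$ are not active, so $T$ is $\chi$-complete. The main task is to show that $T$ is normal, and for this we prove a stronger statement.

Let $\theta$ be an infinite cardinal and let $\gamma<\beta<\kappa$. A \emph{$\theta$-schedule on $(\gamma,\beta]$} is a function $a$ such that:
\begin{itemize}
\item $\dom(a)\s(\gamma,\beta]$ and $|\dom(a)|\le\theta$;
\item for every $\varepsilon\in\dom(a)$, we have $\cf(\varepsilon)>\theta$, and $a(\varepsilon)$ is a maximal antichain of $T\rest\varepsilon$.
\end{itemize}
A node \emph{fulfills} $a$ if it extends an element of $a(\varepsilon)$ for every $\varepsilon\in\dom(a)$.

\begin{claim}\label{schedule} For every $\beta<\kappa$:
\begin{enumerate}
\item[$(1)_\beta$] Every node of $T\rest\beta$ has an extension in $T_\beta$.
\item[$(2)_\beta$] If $\theta$ is an infinite cardinal, $\theta\le\gamma<\beta$, and $a$ is a $\theta$-schedule on $(\gamma,\beta]$, then every $x\in T_\gamma$ has an extension in $T_\beta$ that fulfills $a$.
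\end{enumerate}
\end{claim}
\begin{proof} We use induction on $\beta$. Assume that both clauses hold below $\beta$.

\underline{Step 1.} We prove $(2)_\beta$ in the case that $\beta$ is a limit ordinal and $\cf(\beta)\le\theta$.

Put $\nu:=\cf(\beta)$. Fix a strictly increasing continuous sequence $\langle\gamma_i\mid i\le\nu\rangle$ with $\gamma_0=\gamma$ and $\gamma_\nu=\beta$, and let
$$Z:=\{\gamma_i\mid 0<i\le\nu,\ i\text{ is a limit ordinal, and }\gamma_i\text{ is active}\}.$$
For each $\delta\in Z$ we have $\theta\le\gamma<\delta$, so there are $\theta^+$ many ordinals in $(\gamma,\delta)$ of cofinality $>\theta$ that catch $A_\delta$. As $|Z|\le\theta$ and $|\dom(a)|\le\theta$, we may choose one such ordinal $\varepsilon_\delta$ for each $\delta\in Z$, in such a way that the $\varepsilon_\delta$'s are pairwise distinct and lie outside $\dom(a)$. Extend $a$ to a $\theta$-schedule $a'$ on $(\gamma,\beta]$ by letting
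$$a'(\varepsilon_\delta):=A_\delta\cap(T\rest\varepsilon_\delta)\qquad(\delta\in Z).$$

If $i\le\nu$ is a nonzero limit ordinal, then $\cf(\gamma_i)\le\theta$, and hence $\gamma_i\notin\dom(a')$. Therefore each element of $\dom(a')$ belongs to $(\gamma_i,\gamma_{i+1}]$ for a unique $i<\nu$. We now build an increasing sequence of nodes $x_i\in T_{\gamma_i}$, for $i\le\nu$, starting with $x_0:=x$.

$\br$ Given $x_i$ with $i<\nu$, note that $\theta\le\gamma_i<\gamma_{i+1}<\beta$. By $(2)_{\gamma_{i+1}}$, there is an extension $x_{i+1}\in T_{\gamma_{i+1}}$ of $x_i$ that fulfills $a'\rest(\gamma_i,\gamma_{i+1}]$.

$\br$ For a nonzero limit $i\le\nu$, let $x_i:=\bigcup_{j<i}x_j$, which is in $B_{\gamma_i}$. If $\gamma_i$ is not active, then $x_i\in T_{\gamma_i}$. If $\delta:=\gamma_i$ is active, then $\varepsilon_\delta\in(\gamma_j,\gamma_{j+1}]$ for some $j<i$. So $x_{j+1}$ extends an element of $a'(\varepsilon_\delta)\s A_\delta$, and again $x_i\in T_{\gamma_i}$.

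The node $x_\nu$ fulfills $a'$, and hence $a$.

\underline{Step 2.} We prove $(1)_\beta$. This is clear if $\beta$ is zero or a successor, so let $\beta$ be a limit ordinal and let $x\in T\rest\beta$.

$\br$ Suppose that $\beta$ is singular. By the induction hypothesis, extend $x$ to a node of some level $\gamma$ with $\cf(\beta)\le\gamma<\beta$. Then apply Step~1 with $\theta:=\cf(\beta)$ and the empty schedule.

$\br$ Suppose that $\beta$ is regular. If $\beta$ is active, first replace $x$ by an extension in $T\rest\beta$ that extends an element of $A_\beta$. Choose a club in $\beta$ that is disjoint from $S$ and lies above the height of $x$. Build an increasing sequence of extensions of $x$ along this club, using the induction hypothesis at successor steps and unions at limit steps. The unions are in $T$, because no point of the club is active. The union of the whole sequence belongs to $T_\beta$.

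\underline{Step 3.} We prove $(2)_\beta$ in the remaining case, that $\beta$ is a successor or $\cf(\beta)>\theta$.

In this case there is $\beta'$ with $\gamma\le\beta'<\beta$ and $\dom(a)\cap\beta\s(\gamma,\beta']$. By $(2)_{\beta'}$, or trivially if $\beta'=\gamma$, extend $x$ to a node $y\in T_{\beta'}$ that fulfills $a\rest\beta$. If $\beta\in\dom(a)$, then $y$ is comparable with an element of $a(\beta)$, and we replace $y$ by the longer of the two. In any case $y\in T\rest\beta$, so by $(1)_\beta$ it has an extension in $T_\beta$.
\end{proof}

Thus $T$ is a normal $\kappa$-tree.

\begin{claim} Every antichain of $T$ has size $<\kappa$.
\end{claim}
\begin{proof} Let $A$ be a maximal antichain. As the levels of $T$ have size $<\kappa$, there is a club $E\s\kappa$ all of whose elements catch $A$. For every infinite cardinal $\theta<\kappa$, the set $E\cap E^\kappa_{\theta^+}$ is cofinal in $\kappa$. So there is a club $D\s E$ such that, whenever $\beta\in D$ and $\theta,\gamma<\beta$, the interval $(\gamma,\beta)$ contains $\theta^+$ many elements of $E\cap E^\kappa_{\theta^+}$.

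Pick $\beta\in S\cap D$ with $A_\beta=A\cap{}^{<\beta}2$. Then $\beta$ is active, so every node of height $\ge\beta$ properly extends an element of $A$. Hence $A\s T\rest\beta$.
\end{proof}

Every node of $T$ has two immediate successors, so a cofinal branch would give an antichain of size $\kappa$. Therefore $T$ is Souslin.
\end{proof}

We can now prove Theorem~A.

\begin{cor}\label{corA} Suppose that $\kappa$ is not Mahlo and that $\DR(\kappa)$ holds. Then there exists a normal $\aleph_1$-complete $\kappa$-Souslin tree.

In particular, such a tree exists under either hypothesis of Theorem~A.
\end{cor}
\begin{proof} Fix a club $K\s\kappa$ of singular strong-limit cardinals, and let $S:=K\cap E^\kappa_{>\omega}$. By Lemma~\ref{getdiamond}, $\diamondsuit(S)$ holds. If $\alpha<\kappa$ is inaccessible, then $\alpha\notin K$, so $S\cap\alpha$ is bounded in $\alpha$. Now apply Theorem~\ref{souslin} with $\chi:=\aleph_1$. The last assertion follows from Lemma~\ref{getDR}.
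\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}] Suppose that $\delta$ is $\lambda$-strongly compact for an inaccessible $\lambda>\delta$. The least inaccessible above $\delta$ is not Mahlo and carries a $\delta$-complete uniform ultrafilter, so Theorem~A applies to it. This covers the first assertion, because a huge cardinal is $\lambda$-supercompact for every $\lambda$ below its target, and there are inaccessibles between the two.

An extendible cardinal $\delta$ is strongly compact and implies that there is a proper class of inaccessibles. For each $\gamma\ge\delta$, apply Theorem~A to the least inaccessible above $\gamma$.
\end{proof}

\section{Narrowing a wide tree}\label{sec3}

Throughout this section, $\kappa$ is not weakly compact. We begin with a standard fact.

\begin{lemma}\label{code} There is an antichain $W\s{}^{<\kappa}2$ of size $\kappa$ such that every $x\in{}^\kappa2$ has an initial segment in $W$.
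\end{lemma}
\begin{proof} Fix a $\kappa$-Aronszajn tree $U=(\kappa,<_U)$. For $u<\kappa$, let $f_u\in{}^\kappa2$ be the characteristic function of $\{v\mid v<_Uu\}$. For $\alpha<\kappa$, let $h(\alpha):=\sup\{\hgt_U(v)+1\mid v<\alpha\}$. Then
$$A:=\{f_u\rest\alpha\mid u,\alpha<\kappa,\ \hgt_U(u)\ge h(\alpha)\}$$
is a subtree of ${}^{<\kappa}2$ of height $\kappa$.

Suppose that all proper initial segments of some $x\in{}^\kappa2$ are in $A$. Then $x^{-1}\{1\}$ is a chain of $U$. It meets each level $U_\gamma$, as one sees by considering $x\rest\alpha$ for an $\alpha$ with $U_\gamma\s\alpha$. This is impossible.

Let $W$ be the set of minimal elements of ${}^{<\kappa}2\setminus A$. We have just seen that every $x\in{}^\kappa2$ has an initial segment in $W$. As $A$ has height $\kappa$, the lengths of the elements of $W$ are cofinal in $\kappa$.
\end{proof}

The next lemma uses the coding behind the theorem of Hung and Negrepontis \cite{HN}, that ${}^\kappa2$ and ${}^\kappa\kappa$ are homeomorphic in the bounded topology. A subtree $R\s{}^{<\kappa}\kappa$ is \emph{fully splitting} if $s\conc\langle i\rangle\in R$ for all $s\in R$ and $i<\kappa$.

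\begin{lemma}\label{narrow} Suppose that $R\s{}^{<\kappa}\kappa$ is a normal subtree of height $\kappa$ with no cofinal branch.

Then $R$ embeds densely into a normal $\kappa$-Aronszajn tree $T\s{}^{<\kappa}2$. If $R$ is fully splitting and $\chi$-complete, then $T$ is $\chi$-complete.
\end{lemma}
\begin{proof} Enumerate the set $W$ of Lemma~\ref{code} injectively as $\langle w_i\mid i<\kappa\rangle$. No $w_i$ is empty. For $s\in{}^{<\kappa}\kappa$, let $c(s)\in{}^{<\kappa}2$ be the concatenation of $\langle w_{s(\xi)}\mid\xi<\dom(s)\rangle$. The map $c$ is strictly increasing, and it preserves incomparability because $W$ is an antichain.

Let $T$ be the set of all initial segments of elements of $c[R]$. Then $c\rest R$ is a dense embedding into $T$. As $\dom(c(s))\ge\dom(s)$, the normality of $R$ makes $T$ a normal $\kappa$-tree. We also have
\begin{equation}\tag{$*$} c(s)\in T\implies s\in R.\end{equation}
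Indeed, if $c(s)\s c(s')$ with $s'\in R$, then $s$ and $s'$ are comparable, and $s'$ is not a proper initial segment of $s$.

Suppose that $x\in{}^\kappa2$ is a cofinal branch through $T$. Every tail of $x$, reindexed as an element of ${}^\kappa2$, begins with some $w_i$. So we may recursively define $f:\kappa\rightarrow\kappa$ with $c(f\rest\alpha)\s x$ for all $\alpha<\kappa$. By $(*)$, $f$ is a cofinal branch through $R$, a contradiction. Thus $T$ is Aronszajn.

Finally, suppose that $R$ is fully splitting and $\chi$-complete. Let $t\in{}^{<\kappa}2$ have limit length of cofinality $<\chi$, with all of its proper initial segments in $T$. The set $\{s\mid c(s)\s t\}$ is a chain that is closed under unions, so it has a largest element $s$.

$\br$ Suppose that $c(s)\ne t$. Then $s\in R$ by $(*)$. Write $t=c(s)\conc u$. By the maximality of $s$, no initial segment of $u$ is in $W$. Extending $u$ to an element of ${}^\kappa2$, we see that $u\s w_i$ for some $i$. So $t\s c(s\conc\langle i\rangle)$, and $t\in T$.

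$\br$ Suppose that $c(s)=t$. By $(*)$, every proper initial segment of $s$ is in $R$. If $s$ has successor length, then $s\in R$ by full splitting. Otherwise $\cf(\dom(s))=\cf(\dom(t))<\chi$, and $s\in R$ by completeness. In both cases $t\in T$.
\end{proof}

We are ready for the first clause of Theorem~C.

\begin{thm}\label{algebras} For a complete Boolean algebra $\mathbb B$, the following are equivalent:
\begin{enumerate}
\item $\mathbb B\cong\RO(T)$ for a normal distributive $\kappa$-Aronszajn tree $T$;
\item $\mathbb B$ is distributive, has a dense subset of size $\le\kappa$, and has an obstruction.
\end{enumerate}
Moreover, suppose that (2) holds, that $\mathbb B$ has a dense $\chi$-closed subset, and that every nonzero element of $\mathbb B$ lies above an antichain of size $\kappa$. Then $T$ may be taken to be $\chi$-complete.
\end{thm}
\begin{proof} $(1)\implies(2)$: The tree $T$ has size $\kappa$. By normality, its levels are maximal antichains. They form an obstruction, since a pairwise compatible selection from them is a cofinal branch.

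$(2)\implies(1)$: Let $\{d_\alpha\mid\alpha<\kappa\}$ be dense in $\mathbb B^+$, and let $\langle A_\alpha\mid\alpha<\kappa\rangle$ be an obstruction. Note that antichains of $\mathbb B$ have size $\le\kappa$. We define a subtree $R\s{}^{<\kappa}\kappa$ and a map $b:R\rightarrow\mathbb B^+$ by recursion on levels, starting with $b(\emptyset):=1$.

$\br$ Given $s\in R_\alpha$, partition $b(s)$ into nonzero pieces $\langle b_i\mid i<\mu\rangle$, with $\mu\le\kappa$, such that each piece is below an element of $A_\alpha$, and is either below $d_\alpha$ or disjoint from $d_\alpha$. For each $i<\mu$, put $s\conc\langle i\rangle$ into $R$, and let $b(s\conc\langle i\rangle):=b_i$.

$\br$ For a limit $\alpha$, put $s\in{}^\alpha\kappa$ into $R$ iff all of its proper initial segments are in $R$ and $b(s):=\bigwedge_{\xi<\alpha}b(s\rest\xi)$ is nonzero.

By induction on $\alpha$, the map $b$ sends $R_\alpha$ bijectively onto a maximal antichain of $\mathbb B$. At limit steps this is the distributivity of $\mathbb B$. It follows that $R$ is normal of height $\kappa$, and that $b$ preserves order and incompatibility. Each $d_\alpha$ meets $b(s)$ for some $s\in R_{\alpha+1}$, and then $b(s)\le d_\alpha$. So $b$ is a dense embedding.

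A cofinal branch through $R$ would select pairwise compatible elements from the $A_\alpha$'s, so there is none. By Lemma~\ref{narrow}, there is a normal $\kappa$-Aronszajn tree $T$ with $\RO(T)\cong\RO(R)\cong\mathbb B$. In particular, $T$ is distributive.

Under the additional hypotheses, choose every partition to have exactly $\kappa$ many pieces, all taken from the dense $\chi$-closed subset. Then $R$ is fully splitting. At a limit level of cofinality $<\chi$, every infimum considered above is nonzero, so $R$ is $\chi$-complete. Hence $T$ is $\chi$-complete as well.
\end{proof}

\section{A distributive Aronszajn tree in $\zfc$}\label{sec4}

It remains to find a poset to which Theorem~\ref{algebras} applies. We use a dichotomy. The first candidate adds a square sequence on a club of singular ordinals, in the style of Jensen. If it has no obstruction, then such a sequence already exists. That sequence yields a stationary set through whose complement a club can be shot, as in \cite{AS}.

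\begin{lemma}\label{poset} There is a $\chi$-closed poset $\mathbb Q$ of size $\kappa$ such that:
\begin{enumerate}
\item $\mathbb Q$ has an obstruction;
\item below every condition there is an antichain of size $\kappa$;
\item $\mathbb Q$ is distributive in $V$, and in every extension of $V$ by a distributive poset.
\end{enumerate}
\end{lemma}
\begin{proof} Below, $V'$ stands for $V$ or for an extension of $V$ by a distributive poset. In $V'$, the cardinal $\kappa$ is inaccessible and $V_\kappa$ is unchanged. For both posets in this proof, we silently adjoin a largest element.

Let $\mathbb S$ consist of all pairs $p=(e,\langle C_\alpha\mid\alpha\in\Gamma\rangle)$ such that:
\begin{itemize}
\item $e$ is a closed subset of $\kappa$ with a maximum, denoted by $\gamma^p$;
\item $\acc(e)\cap E^\kappa_{\ge\chi}\s\Gamma\s\acc(e)$;
\item for $\alpha\in\Gamma$, the set $C_\alpha\s e$ is a club in $\alpha$ with $\otp(C_\alpha)<\alpha$;
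\item for $\alpha\in\Gamma$ and $\beta\in\acc(C_\alpha)$, we have $\beta\in\Gamma$ and $C_\beta=C_\alpha\cap\beta$.
\end{itemize}
Put $q\le p$ iff $p$ is the restriction of $q$ to $\gamma^p+1$. Compatible conditions are comparable.

The poset $\mathbb S$ has size $\kappa$. It is $\chi$-closed, since a new maximum of cofinality $<\chi$ need not be put into $\Gamma$. It satisfies Clause~(2), since adding different single points above $\gamma^p$ gives incompatible conditions.

\begin{claim} $\mathbb S$ is distributive in $V'$.
\end{claim}
\begin{proof} Work in $V'$. Let $\theta<\kappa$ be an infinite cardinal, let $\langle D_i\mid i<\theta\rangle$ be dense open sets, and let $p\in\mathbb S$. We build a decreasing sequence $\langle p_i\mid i\le\theta\rangle$ for which the ordinals $\gamma_i:=\gamma^{p_i}$ form a strictly increasing continuous sequence.

Choose $p_0\le p$ with $\gamma_0>\theta$. Given $p_i$, choose $p_{i+1}\le p_i$ in $D_i$ with $\gamma_{i+1}>\gamma_i$. At a limit $i$, take the union of the earlier conditions, add the point $\gamma_i:=\sup_{j<i}\gamma_j$, and let $C_{\gamma_i}:=\{\gamma_j\mid j<i\}$. This club has order-type $i\le\theta<\gamma_i$. Its accumulation points are the $\gamma_j$ for nonzero limit $j<i$, and at each of them it agrees with the club chosen earlier. So $p_i$ is a condition. Finally, $p_\theta\in\bigcap_{i<\theta}D_i$.
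\end{proof}

\underline{Case 1.} Suppose that $\{\gamma^p\mid p\in H\}$ is bounded in $\kappa$ for every chain $H\s\mathbb S$.

For each $\alpha<\kappa$, choose a maximal antichain $A_\alpha$ inside the dense set $\{p\mid\gamma^p>\alpha\}$. A pairwise compatible selection from these antichains would be a chain contradicting the case hypothesis. So $\mathbb Q:=\mathbb S$ is as required.

\underline{Case 2.} Suppose otherwise. The union of an unbounded chain is a club $E\s\kappa$ together with a sequence $\langle C_\alpha\mid\alpha\in\Gamma\rangle$ satisfying the last three requirements in the definition of $\mathbb S$, with $E$ in place of $e$. By Fodor's lemma, there is $\eta<\kappa$ such that
$$S:=\{\alpha\in\acc(E)\cap E^\kappa_\chi\mid\otp(C_\alpha)=\eta\}$$
is stationary. By coherence, $|\acc(C_\alpha)\cap S|\le1$ for all $\alpha\in\Gamma$.

Let $\mathbb Q$ consist of all closed subsets of $\kappa$ that have a maximum and are disjoint from $S$, ordered by end-extension. It has size $\kappa$, and it is $\chi$-closed because $S\s E^\kappa_\chi$. Clause~(2) holds as before, adding successor ordinals. For Clause~(1), choose a maximal antichain inside $\{q\mid\max(q)>\alpha\}$ for each $\alpha<\kappa$. The union of a pairwise compatible selection would be a club disjoint from $S$, so these antichains form an obstruction.

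\begin{claim} $\mathbb Q$ is distributive in $V'$.
\end{claim}
\begin{proof} Work in $V'$. Let $\theta$ be a cardinal with $\chi\le\theta<\kappa$, let $\langle D_i\mid i<\theta\rangle$ be dense open sets, and let $p\in\mathbb Q$. As $\kappa$ is inaccessible, there is a club $F\s\kappa$ with the following property: if $\beta\in F$, $i<\theta$ and $\max(q)<\beta$, then $q$ has an extension in $D_i$ whose maximum is below $\beta$.

Pick $\alpha\in\acc(E\cap F)$ of cofinality $\theta^+$ above $\max(p)$. Then $\alpha\in\Gamma$, and $\acc(C_\alpha)\cap F$ is a club in $\alpha$ containing at most one point of $S$. So there is a strictly increasing continuous sequence $\langle\gamma_i\mid i\le\theta\rangle$ of elements of $F\setminus S$ with $\gamma_0>\max(p)$.

Let $p_0:=p\cup\{\gamma_0\}$. Given $p_i$ with maximum $\gamma_i$, extend it to some $q\in D_i$ with $\max(q)<\gamma_{i+1}$, and let $p_{i+1}:=q\cup\{\gamma_{i+1}\}$. At a limit $i$, let $p_i:=\bigcup_{j<i}p_j\cup\{\gamma_i\}$. Then $p_\theta$ is an extension of $p$ that belongs to every $D_i$.
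\end{proof}
Thus $\mathbb Q$ is as required in Case~2 as well.
\end{proof}

\begin{cor}\label{corC} Suppose that $\kappa$ is not weakly compact. Then there is a normal, $\chi$-complete, distributive $\kappa$-Aronszajn tree $T$ such that, for every distributive poset $\mathbb P$ of size $\le\kappa$, the product $\mathbb P\times T$ is forcing equivalent to a normal distributive $\kappa$-Aronszajn tree.
\end{cor}
\begin{proof} Let $\mathbb Q$ be given by Lemma~\ref{poset}, with obstruction $\langle A_\alpha\mid\alpha<\kappa\rangle$. The canonical image of $\mathbb Q$ in $\RO(\mathbb Q)$ is dense, and it is $\chi$-closed: conditions whose images are comparable are themselves comparable, and the image of a proper extension is strictly smaller. Theorem~\ref{algebras} gives a normal, $\chi$-complete, distributive $\kappa$-Aronszajn tree $T$ with $\RO(T)\cong\RO(\mathbb Q)$.

Given $\mathbb P$, the product $\mathbb P\times T$ is forcing equivalent to $\mathbb P\times\mathbb Q$. The latter has size $\kappa$, and it is distributive by Lemma~\ref{poset}(3). The sequence $\langle\{1_{\mathbb P}\}\times A_\alpha\mid\alpha<\kappa\rangle$ is an obstruction for it. Now apply Theorem~\ref{algebras} again.
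\end{proof}

Theorem~B follows.

\begin{cor}\label{corB} The following are equivalent:
\begin{enumerate}
\item $\kappa$ is not weakly compact;
\item there is a $\kappa$-Aronszajn tree that is not special;
\item for every infinite regular $\chi<\kappa$, there is a normal, $\chi$-complete, distributive $\kappa$-Aronszajn tree.
\end{enumerate}
\end{cor}
\begin{proof} Corollary~\ref{corC} gives $(1)\implies(3)$. Weakly compact cardinals have the tree property, so $(2)\implies(1)$.

For $(3)\implies(2)$, let $T$ be a normal distributive $\kappa$-Aronszajn tree, and suppose that $r:T\rightarrow T$ witnesses that $T$ is special. Forcing with $T$ adds a cofinal branch $\langle t_\alpha\mid\alpha<\kappa\rangle$ and keeps $\kappa$ regular. Apply Fodor's lemma in the extension to $\alpha\mapsto\hgt(r(t_\alpha))$. This shows that $r$ is constant on $\kappa$ many nodes of the branch. But a union of fewer than $\kappa$ antichains contains no chain of size $\kappa$.
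\end{proof}

\begin{remark} Suppose that $\kappa$ is not weakly compact, and that $\mathbb P$ is a distributive poset of size $\kappa$ forcing a given stationary $S\s\kappa$ to be nonstationary. Then $\mathbb P$ is itself forcing equivalent to a $\kappa$-Aronszajn tree. Indeed, let $\dot C$ name a club disjoint from $S$, and for each $\alpha<\kappa$ choose a maximal antichain deciding the first $\alpha+1$ elements of $\dot C$. A pairwise compatible selection would produce a ground-model club disjoint from $S$, so these antichains form an obstruction.
\end{remark}

\end{document}
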